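\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmain}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}} \def\R{\mathbb{R}} \def\Z{\mathbb{Z}}
\def\T{\mathbb{T}} \def\disk{\mathbb{D}}
\def\sm{\setminus} \def\eps{\varepsilon} \def\vp{\varphi}
\def\vt{\vartheta} \def\om{\omega} \def\la{\lambda}
\def\al{\alpha} \def\be{\beta} \def\ga{\gamma} \def\Ga{\Gamma}
\def\le{\leqslant} \def\ge{\geqslant}
\def\bd{\mathrm{Bd}} \def\dist{\mathrm{dist}} \def\diam{\mathrm{diam}}
\def\re{\operatorname{Re}} \def\im{\operatorname{Im}}

\begin{document}

\title[Cremer points are cutpoints]
{Cremer points are cutpoints of polynomial Julia sets of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

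\begin{abstract}
We prove that uncountably many external rays land at every Cremer periodic
point of every polynomial with connected Julia set. Nothing is assumed about
the degree, the rotation number or the recurrence of critical points. It
follows that all periodic points of a connected polynomial Julia set are
accessible, and that a Cremer point is a cutpoint of infinite order of every
non-degenerate invariant continuum containing it. The main step is to extend
the angle at an irrationally neutral fixed point to a continuous function on
the punctured plane that is constant on external rays.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

External rays are the main link between the topology of a connected
polynomial Julia set and its combinatorics. By theorems of Douady and Yoccoz,
a repelling or parabolic periodic point is the landing point of a finite
non-empty set of rays \cite[\S18]{M}. Blokh, Oversteegen and Timorin
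\cite{bot} showed that these rays account for all the ways in which such a
point can cut an invariant subcontinuum. The only other periodic points of the
Julia set are \emph{Cremer points}, i.e., non-linearizable irrationally
neutral points. Whether a ray can land at a Cremer point, and into how many
pieces such a point cuts the Julia set, are Questions 4 and 6 in
\cite[\S1]{bie}, posed there in degree two. In this paper we prove the landing
theorem for Cremer points in all degrees.

\subsection*{Standing notation}
We fix a polynomial $P$ of degree $d\ge2$ whose filled Julia set $K$ is
connected, and set $J=\bd(K)$. The external ray of argument $t\in\R/\Z$ is
denoted by $R_t$, so that $P(R_t)=R_{dt}$. The unit disk is $\disk$, the disk
of radius $r$ about $z$ is $\disk(z,r)$, and $\T=\R/2\pi\Z$. A set $Q$ is
\emph{invariant} if $P(Q)\subset Q$. A point $z$ of a continuum $Q$ is a
\emph{cutpoint of infinite order} if $Q\sm\{z\}$ has infinitely many
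components. The letters $C,c$ denote positive constants that depend only on
$P$ and may change from line to line, and $X\lesssim Y$ means $X\le CY$.

\begin{thmain}
Let $z$ be a Cremer periodic point of $P$. Then uncountably many external rays
land at $z$. Moreover, $z$ is a cutpoint of infinite order of every
non-degenerate invariant continuum containing it, in particular of $J$ and of
$K$. Hence every periodic point of $J$ is the landing point of an external ray.
\end{thmain}

The Main Theorem is deduced from a more detailed statement.

\begin{thm}\label{t:angle}
Suppose that $P(0)=0$ and $P'(0)=e^{i\om}$, where $\om/2\pi$ is irrational.
There are a continuous function $\Theta:\C\sm\{0\}\to\T$ and a finite set
$A\subset\T$ with the following properties.
\begin{enumerate}
\item $\Theta(z)-\arg z\to0$ as $z\to0$, and $\Theta(P(z))=\Theta(z)+\om$
whenever $\Theta(z)\notin A$.
\item $\Theta$ takes a constant value $h(t)$ on each ray $R_t$, and
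$h:\R/\Z\to\T$ is a monotone map of degree one.
\item For almost every $x\in\T$ there is exactly one $t$ with $h(t)=x$. If $0$
is a Cremer point, then $R_t$ lands at $0$. If $0$ is a Siegel point, then
$R_t$ lands together with the internal ray of angle $x$ of the Siegel disk.
\end{enumerate}
\end{thm}

Let us compare this with earlier work. In a quadratic Cremer Julia set, only
the Cremer point and its preimages can be cutpoints \cite{sz}; it was noted in
\cite{zak} that accessibility of the Cremer point could not be decided in any
example. Kiwi \cite{kiw} proved that small cycles force a critical point to be
inaccessible, and Blokh and Oversteegen \cite{bo} studied impressions of rays
in Cremer Julia sets of higher degree. Renormalization gives a detailed
description of the maximal \emph{hedgehog} (see \cite{per}) for quadratic
polynomials \cite{che,dl}. Its bounds were recently extended to polynomials
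whose critical points all lie on the boundary of a bounded type Siegel disk,
and to their limits \cite{dlz}. In the Siegel case, landing of rays follows
from local connectivity under arithmetic assumptions \cite{pz,yan}. Observe
that the Main Theorem has no local explanation: by \cite{bis}, the fixed point
of a non-linearizable germ can be inaccessible from the complement of a
hedgehog.

We do not use renormalization. Instead, we uniformize from $0$ the disks
bounded by equipotentials, and prove that the resulting angular coordinates
converge uniformly (Sections \ref{s:disks}--\ref{s:long}). The reason is that
a short path from $0$ to another preimage of $0$ keeps the rays from winding.
In Section \ref{s:land}, pullbacks of such a path trap the tails of rays in
small loops. Some of the ideas have precedents. In Section \ref{s:barrier} a
defect is amplified by iteration until it becomes absurd, as in
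\cite{kah,dl}. The treatment of large partial quotients is modeled on the study
of conformal radii and exploding cycles in \cite{yoc,bc}. The function $h$ is
of the kind associated with rotation sets of arguments, cf.\ \cite{GM}. We
freely use the Koebe theorems, the Beurling estimate of harmonic measure and
extremal length, for which see \cite{gar}.

\section{Equipotential disks around a neutral point}\label{s:disks}

\subsection{Coordinates}
From now on $P(0)=0$ and $P'(0)=\la=e^{i\om}$, where $\theta=\om/2\pi$ is
irrational. Let $O$ be the set of non-zero preimages of $0$. Write $\|\cdot\|$
for the distance to $\Z$. A \emph{denominator} is the denominator $q$ of a
continued fraction convergent $m/q$ of $\theta$. If $p<q<q'$ are consecutive
denominators, then $pm\equiv\pm1\pmod q$ and $1/(2q')<\|q\theta\|<1/q'$. The
points $j\om\in\T$, $0\le j<q$, are $\pi/q$-separated, and $j\om$ is within
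$2\pi\|q\theta\|$ of $2\pi jm/q$. In particular, these points are
$4\pi/q$-dense. Throughout, $q$ is assumed large, and $o(1)$ refers to
$q\to\infty$.

Let $G$ be the Green function of $K$. Fix $G_0$ so large that $G<G_0$ on
$\disk(0,10^4\diam K)$. Define the \emph{escape time} $\tau=\log_d(G_0/G)$,
with $\tau=\infty$ on $K$; then $\tau\circ P=\tau-1$. For real $s\ge0$, set
$D_s=\{\tau>s\}$. These are Jordan disks shrinking to $K$, and
$P:D_{s+1}\to D_s$ is proper. Let $\vp_s:\disk\to D_s$ be the Riemann map with
$\vp_s(0)=0$ and $\rho_s=\vp_s'(0)>0$. Set
\[
Z_s=\vt_s+ig_s=-i\log\vp_s^{-1}\in\C/2\pi\Z .
\]
Thus $g_s$ is the Green function of $D_s$ with pole $0$. Extend $\vt_s$ to a
continuous function $\C\sm\{0\}\to\T$ that is constant on each $R_t\sm D_s$.
Note that $\vt_s(z)-\arg z\to0$ as $z\to0$. Hyperbolic metrics have curvature
$-1$.

Set $\delta(u,s)=\log(\rho_u/\rho_s)$ and $\eps_s=\delta(s,s+1)$. If
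$g_s(\cdot,o)$ is the Green function of $D_s$ with pole $o$, then, counting
multiplicities,
\begin{equation}\label{e:green}
g_s(P(z))=g_{s+1}(z)+\sum_{o\in O}g_{s+1}(z,o),\qquad
\eps_s=\sum_{o\in O}g_{s+1}(o).
\end{equation}
The second formula follows from the first as $z\to0$, since $|\la|=1$. It shows
that $\eps_s$ decreases with $s$. As $|P(z)|\le|z|+C|z|^2$ near $0$, we have
$\disk(0,c/s)\subset D_s$ for $s\ge 2$. Therefore
\begin{equation}\label{e:triv}
\rho_s\ge c/s,\qquad \eps_s\lesssim (\log s)/s .
\end{equation}

\subsection{Straight maps}
\begin{dfn}
Let $j\ge0$ be an integer and $0\le u\le s-j$. The \emph{error} of the map
$P^j:D_s\to D_u$ is the function
\[
Z_u(P^j(z))-Z_s(z)-j\om-i\delta(u,s).
\]
The map is \emph{$Y$-straight} if its error is at most $Y$ in modulus on
$\{g_s\ge Y\}$. Here $Y$ is always small. The case $j=0$ is that of an
inclusion.
\end{dfn}

\begin{lem}\label{l:schwarz}
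Let $\delta=\delta(u,s)$. If $C\delta\le y\le1$, then the error is
$O(\delta/y)$ on $\{g_s\ge y\}$. In particular, for small $\delta$ the map is
$C\sqrt\delta$-straight.
\end{lem}

\begin{proof}
The function $k(w)=\vp_u^{-1}(P^j(\vp_s(w)))/w$ is bounded by $1$, and
$k(0)=\la^je^{-\delta}$. By the Schwarz--Pick lemma,
$|k(w)-k(0)|\le2\delta/(1-|w|)$.
\end{proof}

The \emph{oscillation} of a $\T$-valued function on a path is that of its
continuous lift to $\R$. A straight map rotates paths even if they run close
to the boundary.

\begin{lem}\label{l:path}
Let $P^j:D_s\to D_u$ be $Y$-straight, and let $\delta(u,s)\le Y$. Suppose that
the values of $\vt_s$ along a path $\ga\subset D_s\sm\{0\}$ pass from $x-Y$ to
$x+Y$. Then $P^j(\ga)$ contains a non-zero point at which $\vt_u$ is within
$CY$ of $x+j\om$.
\end{lem}

\begin{proof}
We may assume that $\ga$ lies in the sector $|\vt_s-x|\le Y$ and joins its
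sides. If $g_s\ge Y$ somewhere on $\ga$, we are done. Otherwise, within this
sector, $\ga$ separates the point $z$ with $Z_s(z)=x+2iY$ from $\bd(D_s)$.
Hence $\ga$ has harmonic measure at least $c$ seen from $z$ in $D_s$. By the
maximum principle, $P^j(\ga)$ has harmonic measure at least $c$ seen from
$P^j(z)$ in $D_u$. Since $Z_u(P^j(z))=x+j\om+O(Y)$, the path $P^j(\ga)$ comes
within $CY$ of $x+j\om$ in the coordinate $Z_u$.
\end{proof}

A \emph{ray segment} is a subarc of an external ray. Its \emph{duration} is
the length of its $\tau$-image. For $s<s'$, let $E(s,s')$ be the supremum of
the oscillations of $\vt_s$ on ray segments in $D_s\sm D_{s'}$.

\begin{lem}\label{l:convert}
If the inclusion $D_{s'}\to D_s$ is $Y$-straight, then
$|\vt_s-\vt_{s'}|\lesssim E(s,s')+Y$ on $\C\sm\{0\}$.
\end{lem}

\begin{proof}
Set $E=E(s,s')$. The function $(\vt_s-\vt_{s'})\circ\vp_{s'}$ lifts to a real
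harmonic function $f$ on $\disk$, continuous up to the boundary, with
$f(0)=0$. Following the rays from $\bd(D_{s'})$ to $\bd(D_s)$, we see that
$x+f(e^{ix})$ is within $E$ of an increasing function. Thus
$f(e^{ix'})\ge f(e^{ix})-(x'-x)-2E$ for $x'>x$. Suppose that $m=\max|f|>8E$.
Then $|f|\ge m/2$ on a boundary arc of length $m/4$, which is a proper arc
since $f(0)=0$. At the point of modulus $e^{-Y}$ under its midpoint, the
Poisson formula gives $|f|\ge m/2-CY$. Hence $m\lesssim Y$. This proves the
estimate on $\overline{D_{s'}}$. Outside $D_{s'}$, the difference changes by at
most $E$ along each ray.
\end{proof}

\begin{lem}\label{l:speed}
For large $s$, we have $|d\vt_s/d\tau|\le4\log d$ along the rays in $D_s$.
\end{lem}

\begin{proof}
Let $\Psi(\zeta)$ be the point with $G=\re\zeta$ on the ray of argument
$\im\zeta/2\pi$. Let $r<\pi$ be the value of $G$ on $\bd(D_s)$. By reflection,
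$f=\vp_s^{-1}\circ\Psi$ extends to $0<\re\zeta<2r$. If $\re\zeta\le r$, then
$f$ is univalent and omits $0$ on $\disk(\zeta,\re\zeta)$. By the Koebe
theorem, $|f'(\zeta)/f(\zeta)|\le4/\re\zeta$.
\end{proof}

\subsection{The rate of shrinking}
The next lemma uses only that $P^m$ has at most $dm$ critical values.

\begin{lem}\label{l:free}
There is $c_0>0$ such that the following holds for large $s$ and integers
$1\le m\le s$. Some point $z$ with $g_s(z)=c_0/(m\log s)$ is the center of a
disk $\disk(z,1000r)\subset D_0$ without critical values of $P^m$, where
$r=\dist(z,\bd(D_s))$.
\end{lem}

\begin{proof}
Set $y=c_0/(m\log s)$, and take $\lfloor1/y\rfloor$ points $z_i$ on
$\{g_s=y\}$, equally spaced in $\vt_s$. Let $r_i=\dist(z_i,\bd(D_s))$. The
disks $\disk(z_i,cr_i)$ are disjoint, and $s^{-C}\le r_i\le2\diam K$ by
\eqref{e:triv} and the Koebe theorem. A given point lies in boundedly many
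disks $\disk(z_i,1000r_i)$ of each dyadic size, hence in at most $C\log s$ of
them. If $c_0$ is small, one of these disks misses all critical values.
\end{proof}

\begin{cor}\label{c:visible}
For large $s$, some $o\in O$ is at hyperbolic distance at most $C\log s$ from
$0$ in $D_s$.
\end{cor}

\begin{proof}
By \eqref{e:green} and monotonicity, it suffices to show that
$\eps_s\ge s^{-8}$ for large integers $s$. Otherwise $\delta(s,2s)\le s^{-7}$.
Take $z,r$ from Lemma \ref{l:free} with $m=s$; then $g_s(z)\ge s^{-2}$. By
Lemma \ref{l:schwarz}, there is $z'$ with $P^s(z')=z$ at which both
$P^s:D_{2s}\to D_s$ and the inclusion $D_{2s}\to D_s$ have hyperbolic
derivative close to $1$. Hence $\dist(z',\bd(D_s))\le5r/|(P^s)'(z')|$.
However, the inverse branch taking $z$ to $z'$ maps $\disk(z,1000r)$
univalently into $D_s$. This contradicts the Koebe one-quarter theorem.
\end{proof}

In the other direction, we need a finite time version of the Siegel--Brjuno
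theorem.

\begin{lem}\label{l:slow}
If $q$ is a denominator and $T=\lfloor e^{\sqrt q}\rfloor$, then
$\delta(8q,T)\le3q^{-1/3}$.
\end{lem}

\begin{proof}
We start with an inequality of Ingham type, cf.\ \cite{ing}. If
$S(j)=\sum_lc_l\la^{lj}$, where $l$ runs over $q$ consecutive integers, then
\begin{equation}\label{e:ingham}
\sup_{j\in\Z}|S(j)|\le\sqrt{6q}\,\max_{0\le j\le4q}|S(j)|.
\end{equation}
Indeed, the Fej\'er kernel $F(x)=\sum_{|j|<2q}(1-|j|/2q)e^{2\pi ijx}$ satisfies
$F(0)=2q$ and $0\le F(x)\le1/(8q\|x\|^2)$. The points $l\theta$ are
$1/(2q)$-separated, so $\sum_{l'\ne l}F((l-l')\theta)\le\pi^2q/6$. Therefore
\[
\sum_{|j|<2q}(1-|j|/2q)\,|S(2q+j)|^2\ge\frac q3\sum_l|c_l|^2,
\]
and \eqref{e:ingham} follows by the Cauchy--Schwarz inequality.

Set $y=q^{-1/3}$, $U_j=P^j\circ\vp_{8q}$ and
$V_{j,m}=(P^m)'\circ U_j=U_{j+m}'/U_j'$. For $j\le8q$, the functions $U_j$ are
uniformly bounded, and $|U_j'(0)|\ge c/q$. Let $j,m\le4q$. By Jensen's
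inequality, the mean of $\log^+|V_{j,m}|$ over $|w|=e^{-y}$ is at most
$C\log q$. Hence $\log|V_{j,m}|\le Cy^{-1}\log q$ for $|w|\le e^{-2y}$.

Since $P$ is formally conjugate to $\zeta\mapsto\la\zeta$, the $k$-th Taylor
coefficient of $U_j$ is a linear combination of the $\la^{lj}$, $1\le l\le k$.
That of $V_{j,m}$ is a linear combination of the $\la^{lj}\la^{l'm}$, where
$0\le l\le k$ and $1\le l'\le k+1$. Denote by $U_j^*$, $V_{j,m}^*$ the Taylor
polynomials of degree less than $q$. By the Cauchy estimates and
\eqref{e:ingham}, they are bounded by $\Lambda=\exp(q^{2/5})$ on
$|w|\le e^{-2y}$ for \emph{all} $j,m\ge0$. The functions
\[
U_0-U_0^*,\qquad P(U_j^*)-U_{j+1}^*,\qquad V_{j+1,m-1}^*P'(U_j^*)-V_{j,m}^*
\]
are bounded there by $C\Lambda^d$ and vanish to order $q$ at $0$. Hence on
$|w|\le e^{-3y}$ they are bounded by $r=\exp(-q^{3/5})$.

Fix such a $w$, and set $e_j=U_j(w)-U_j^*(w)$. We claim that $|e_n|\le r^{3/4}$
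for $n\le2T$. Assume this for all $j<n$. Then
$|e_{j+1}-P'(U_j^*)e_j|\le r+C\Lambda^d|e_j|^2\le 2r$ for $j<n$. Since
$V_{n,0}^*=1$,
\[
e_n=V_{0,n}^*e_0+\sum_{j<n}\bigl(V_{j+1,n-j-1}^*e_{j+1}-V_{j,n-j}^*e_j\bigr)
=O(T\Lambda r),
\]
which proves the claim. Thus $|U_{2T}(w)|\le2\Lambda$, whence
$\tau(\vp_{8q}(w))\ge2T-C\log q>T$. So $D_T$ contains the $\vp_{8q}$-image of
the disk $|w|\le e^{-3y}$.
\end{proof}

\section{Barriers for external rays}\label{s:barrier}

A path from $0$ to a point of $O$ acts as a barrier: a ray segment that gets
around it has an image that winds around $0$.

\begin{prop}\label{p:barrier}
Let $q$ be a denominator, $q^{-1}\le Y\le q^{-1/10}$, $26q\le s<s'$, and
$\delta(s-25q,s)\le Y^2$. Suppose that an arc $\be\subset D_{s'}$ joins $0$ to
a point $o\in O$, and that $\vt_u$ oscillates by at most $Y$ on $\be\sm\{0\}$
for every $u\in[s-25q,s]$. Then $E(s,s')\lesssim Y$.
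\end{prop}

\begin{proof}
Let $a$ be a limit value of $\arg z$ as $z\to0$ along $\be$. Then
$|\vt_u-a|\le Y$ on $\be\sm\{0\}$ for all these $u$. By Lemma \ref{l:schwarz},
all maps $P^j$ between the corresponding disks $D_u$ are $CY$-straight. Fix a
large constant $C_1$. Say that a ray segment $\ga\subset D_u\sm D_{s'}$ is
\emph{$u$-wide} if $\vt_u$ oscillates by at least $C_1Y$ on it.

\emph{Step 1. If $u\in[s-24q,s]$ and $\ga$ is $u$-wide, then $\vt_{u-j}$
oscillates by at least $1$ on $P^j(\ga)$ for some $0\le j\le q$.}

Let $x$ be the midpoint of an arc of length $C_1Y$ traversed by $\vt_u$ along
$\ga$. Choose $j<q$ so that $x+j\om$ is within $4\pi/q$ of $a$. Set
$\ga'=P^j(\ga)$ and $v=u-j$. We may assume that $\vt_v$ oscillates by less than
$1$ on $\ga'$. Then, by Lemma \ref{l:path}, $\ga'$ crosses the sector
$|\vt_v-a|\le C_1Y/3$ of $D_v$ from side to side.

Let $\be'$ be a $P$-lift, starting at $o$, of the radius $\vt_{v-1}=a+\om+\pi$
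of $D_{v-1}$. It ends on $\bd(D_v)$. By Lemma \ref{l:path}, $|\vt_v-a|\le CY$
on $\be'$, since $P(\be')$ has no points with $\vt_{v-1}$ close to $a+\om$.
Thus $\be\cup\be'$ separates the sides of the sector, and $\ga'$ meets it.
Since $\ga'$ is disjoint from $D_{s'}\supset\be$, it meets $\be'$. So
$\vt_{v-1}$ takes the value $a+\om+\pi$ on $P(\ga')$. By Lemma \ref{l:path}, it
also takes a value close to $a+\om$. This completes Step 1.

\emph{Step 2. For $u\in[s-q,s]$, no $u$-wide segment has duration at most $q$.}

Given such a segment, apply Step 1 and cut the image into
$\lfloor1/(C_1Y)\rfloor$ parts of equal duration. One of them is
$(u-j)$-wide. Do this $21$ times. The result is a segment of duration at most
$q(2C_1Y)^{21}\lesssim q^{-11/10}$ and oscillation at least $1/q$, which
contradicts Lemma \ref{l:speed}.

\emph{Step 3. There are no $s$-wide segments.}

By Step 2 and Lemma \ref{l:convert}, $|\vt_u-\vt_s|\lesssim Y$ for
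$u\in[s-q,s]$. Suppose that $s$-wide segments exist, and let $T\ge q$ be the
infimum of their durations. Apply Step 1 to one of duration less than $2T$. On
its image $\vt_s$ oscillates by at least $1/2$. The same is true of the part of
the image in $D_s$, as $\vt_s$ is constant on the rest. One of the three equal
thirds of this part is $s$-wide and has duration less than $T$, a
contradiction.
\end{proof}

\begin{cor}\label{c:short}
Let $q$ be a denominator, $26q\le s<s'$, and
\[
Y=q^{-1}+\delta(s-25q,s')^{1/2}\log s'\le q^{-1/9}.
\]
Then $|\vt_s-\vt_{s'}|\lesssim Y$ on $\C\sm\{0\}$.
\end{cor}

\begin{proof}
Set $\delta=\delta(s-25q,s')$. Let $\be$ be the hyperbolic geodesic of $D_{s'}$
from $0$ to the point $o$ of Corollary \ref{c:visible}, and let
$u\in[s-25q,s]$. The inclusion $D_{s'}\to D_u$ is $C\sqrt\delta$-straight. Hence
$\vt_u$ oscillates by $O(\sqrt\delta)$ on the part of $\be$ where
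$g_{s'}\ge C\sqrt\delta$. The rest of $\be$ lies outside the curve
$g_{s'}=C\sqrt\delta$, so $g_u\lesssim\sqrt\delta$ on it. Its hyperbolic length
in $D_u$ is at most $C\log s'$. Hence $\vt_u$ oscillates on it by
$O(\sqrt\delta\log s')$. Now apply Proposition \ref{p:barrier} with $CY$ in
place of $Y$, and then Lemma \ref{l:convert}.
\end{proof}

\section{Long denominators}\label{s:long}

Call a denominator $q$ \emph{long} if the next denominator satisfies
$q'\ge\exp(q^{1/20})$. The preceding results do not cover all times between
$q$ and $q'$ in this case. Here we use that $P^q$ is extremely close to the
identity.

\medskip

\noindent\textbf{Notation for this section.}
The denominator $q$ is long, and
\[
\ell=\log q,\qquad \al=\|q\theta\|,\qquad s_1=q^{100},\qquad s_*=q'/\ell^5.
\]
We identify $D_{s_1}\sm\{0\}$ with the upper half-cylinder by $Z=Z_{s_1}$, and
call $\im Z$ the \emph{height}.

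\subsection{The return map}
By \eqref{e:triv}, $\delta(s_1-50q,s_1+q)\le q^{-98}$. By Lemma
\ref{l:schwarz}, at heights at least $q^{-3}$ the iterate $P^j$ has the form
\begin{equation}\label{e:rot}
f_j(Z)=Z+j\om+O(q^{-90}),\qquad 0\le j\le q.
\end{equation}
Write $f_q(Z)=Z+\eta(Z)$ with $\eta=O(q^{-90})$; then
$|\eta(i\infty)|=2\pi\al$. Since $f_j$ commutes with $f_q$, at heights at least
$q^{-2}$ we have
\begin{equation}\label{e:sym}
\eta(f_j(Z))=f_j(Z+\eta(Z))-f_j(Z)=\eta(Z)(1+O(q^{-80})).
\end{equation}
The zeros of $\eta$ there form cycles of $P$, each consisting of $q$ points of
almost equal height. Set $y_0=c_0/(2q\log s_1)$, and let $M(y)$ be the maximum
of $\log|\eta|$ at height $\max(y,y_0)$. The function $M$ is non-increasing,
and $\log\al\le M\le0$.

\begin{lem}\label{l:M}
We have $M(0)\ge-C\ell$, and $M$ is Lipschitz with constant $N=Cq\ell^2$. At
most $C\ell^2$ cycles of zeros of $\eta$ reach height $1/q$.
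\end{lem}

\begin{proof}
Take $z,r$ from Lemma \ref{l:free} with $m=q$ and $s=s_1$; the height of $z$ is
$2y_0$. Suppose that $M(y_0)\le-B\ell$ with $B$ large. Then
$|P^q-\mathrm{id}|\le q^{C-B}r$ on $\disk(z,cr)$. The corresponding inverse
branch $\psi$ is univalent on $\disk(z,1000r)$, so $|\psi-\mathrm{id}|\lesssim r$
on $\disk(z,500r)$. By the three circles theorem,
$|\psi-\mathrm{id}|\le q^{C-cB}r$ on $\disk(z,3r)$. Hence the same bound holds
for $P^q$ on $\disk(z,2r)$. If $B$ exceeds a certain constant, then the point
of $\bd(D_{s_1})$ nearest to $z$ stays in $\disk(z,2r)\subset D_0$ under $s_1$
iterations of $P^q$, which is absurd. So $M(y_0)\ge-C\ell$. The maximum of
$\log|\eta|$ is a convex non-positive function of the height on
$[y_0/2,\infty)$, and the Lipschitz bound follows.

Consider a cycle of zeros that reaches height $1/q$. By \eqref{e:rot}, its
Green potential in the region above height $y_0/2$ is at least $cqy_0\ge c/\ell$
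everywhere at height $y_0$. The sum of these potentials is at most
$-\log|\eta|$. Hence there are at most $C\ell^2$ such cycles.
\end{proof}

Set $H=\ell^3/q$. Call a height $y$ \emph{regular} if $y\ge2H$ and $\eta$ has
no zeros with heights in $(y-H,y+H)$. Regular heights form at most $C\ell^2$
intervals. Denote the last of them by $[\bar y,\infty)$. The other heights have
total measure at most $\ell^C/q$.

\begin{lem}\label{l:monom}
Over each interval of regular heights,
\[
\eta(Z)=Be^{ikqZ}(1+o(1)),\qquad \eta'(Z)/\eta(Z)=ikq+o(q)
\]
uniformly, for some $B\ne0$ and some integer $k\ge0$. We have $k=0$ exactly on
$[\bar y,\infty)$.
\end{lem}

\begin{proof}
Let the height $y$ of $Z$ be within $H/2$ of a regular one. By \eqref{e:rot}
and \eqref{e:sym}, within $C/q$ of $Z$ there is a point where
$\log|\eta|\ge M(y)-1$. On the disk of radius $H/3$ about this point, $\eta$
has no zeros and $\log|\eta|\le M(y)+NH$. The Borel--Carath\'eodory inequality
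gives $|\eta'/\eta|\lesssim N$ at $Z$. Hence $|(\eta'/\eta)'|\lesssim N/H$
within $H/4$ of regular heights.

Choose $j<q$ with $j\om=2\pi/q+O(\al)$ in $\T$. By \eqref{e:sym}, the increment
of $\log\eta$ from $Z$ to $Z+2\pi/q$ is $2\pi ik+O(q^{-70})$. By continuity,
the integer $k$ is constant over our interval. For $\chi=\log\eta-ikqZ$ we get
\[
\chi(Z+2\pi/q)=\chi(Z)+O(q^{-70}),\qquad \chi'=O(N/(qH))=O(q/\ell).
\]
So $\chi(Z+2\pi)-\chi(Z)$ is a small multiple of $2\pi i$, i.e., zero. Also,
$\chi$ oscillates by $o(1)$ on horizontal lines, and its mean over a line does
not depend on the line. This proves the formulas. By the argument principle,
$kq$ is the number of zeros above the interval.
\end{proof}

In particular, $|\eta|\le7\al$ above height $\bar y$, and
\begin{equation}\label{e:slope}
M(y)-M(y')\ge q(y'-y)-\ell^C\qquad(0\le y\le y'\le\bar y+C/q).
\end{equation}

\subsection{The shape of the disks}
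For $s\ge s_1$, let $y(s)$ be the largest height of a point of
$\overline{D_{s_1}}\sm D_s$. It is continuous and non-decreasing in $s$, and
$y(s_1)=0$. We measure distances in the coordinate $Z$.

\begin{lem}\label{l:shape}
Let $s\ge s_1$. Every point of height at most $y(s)$ is within $C/q$ of the
complement of $D_s$, and $g_s\lesssim1/q$ at these heights. Above $y(s)$, we
have $0\le g_s-(\im Z-y(s))\lesssim1/q$. Moreover,
$\delta(s_1,s)=y(s)+O(1/q)$, and
\begin{equation}\label{e:coord}
Z_s=Z-i\delta(s_1,s)+O(\ell/q)\qquad\text{if }\im Z\ge y(s)+1/q.
\end{equation}
\end{lem}

\begin{proof}
The complement of $D_s$ is connected, so it contains points of all heights up
to $y(s)$. It is also invariant, so the first claim follows from
\eqref{e:rot}. Extend $g_s$ by zero to the whole cylinder, and let $m$ be its
maximum at height $y(s)$. By the maximum principle, $g_s\le m$ below this
height, and $0\le g_s-(\im Z-y(s))\le m$ above it. Apply the Beurling estimate
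in a disk of radius $C'/q$ about a point where $m$ is attained. For a large
constant $C'$, it gives $m\le(m+C'/q)/2$. So $m\lesssim1/q$. The last two
claims follow by letting $\im Z\to\infty$ and by passing to the conjugate
function.
\end{proof}

Thus, at heights at most $y(s)+C/q$, the hyperbolic metric of $D_s$ is at least
$cq|dZ|$. We deduce that
\begin{equation}\label{e:disp}
|\eta(Z)|\lesssim\frac1q\Bigl(\frac{\al}{g_s(Z)}+\frac{q\eps_s}{g_s(Z)^2}\Bigr)
\qquad(Z\in D_s,\ \ y_0\le\im Z\le y(s)+1/q).
\end{equation}
Indeed, this is obvious unless the sum in parentheses is small. In that case
apply Lemma \ref{l:schwarz} to $P^q:D_{s+q}\to D_s$ and to the inclusion of
these disks. It shows that $P^q$ moves $Z$ a hyperbolic distance at most $C$
times this sum.

\begin{lem}\label{l:eps}
For $s_1\le s\le s_*$, we have $|\log\eps_s-M(y(s))|\lesssim\ell$. Also,
$y(s_*/2)\ge\bar y-\ell^C/q$ and $y(40q')\le\bar y+C/q$.
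\end{lem}

\begin{proof}
If $y(s)\le2y_0$, then $M(y(s))=O(\ell)$, and \eqref{e:disp} at height $3y_0$
gives $\eps_s\ge q^{-C}$. Let $y(s)>2y_0$. Set $\mu=e^{M(y(s))}$ and
$n=\lfloor1/(3N\mu)\rfloor$. Take a point outside $D_s$ at height $y(s)$. Its
first $n$ iterates under $f_q$ stay above height $y(s)-1/N$. Hence
$s-nq>s_1$ and $y(s-nq)\ge y(s)-1/N$. By Lemma \ref{l:shape},
$nq\eps_s\le\delta(s-nq,s)\lesssim1/q$. This gives $\eps_s\le q^C\mu$.

Next, \eqref{e:disp} at height $y(s)+1/N$ gives
$\mu\lesssim N\al/q+N^2\eps_s$. Since $nq<s\le s_*$, we have
$\mu\ge q\ell^5\al/(4N)$, and so $N\al/q=o(\mu)$. Thus $\eps_s\ge q^{-C}\mu$.

A point of height at least $\bar y+300/q$ stays above $\bar y$ for
$40q'/q+1$ iterations of $f_q$. So $y(40q')\le\bar y+C/q$.

Finally, let $u=s_*/2$. While $y(s)$ grows by $1/q$, the number $\log\rho_s$
drops by at most $C/q$. So $y(s)$ crosses the interval $[y-1/q,y]$ in time at
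most $q^Ce^{-M(y)}$. Summing over $y=y(u)-i/q$, $i=0,1,\dots$, and using
\eqref{e:slope}, we get $u-s_1\le\exp(\ell^C-M(y(u)))$. Thus
$M(y(u))\le\log\al+\ell^C$, and \eqref{e:slope} yields
$y(u)\ge\bar y-\ell^C/q$.
\end{proof}

The next two lemmas restrict paths in $D_s$.

\begin{lem}\label{l:climb}
Let $s_1\le s\le s_*$ and $0<y\le y'\le y(s)+1/q$. A path in $D_s$ joining
heights $y$ and $y'$ has hyperbolic length at least
$\frac12(M(y)-M(y'))-\ell^C$.
\end{lem}

\begin{proof}
Moving $y$ or $y'$ by $\ell^C/q$ changes $M$ by at most $\ell^C$. So we may
assume that $y$ is regular and $y\le y'-1/q$. Choose $u\le s$ with
$y(u)=y'-1/q$. At height $y'$ we have $g_u\ge1/q$. At height $y$, Lemmas
\ref{l:monom} and \ref{l:eps} and \eqref{e:disp} give
$e^{M(y)}\le q^Ce^{M(y(u))}/g_u^2$. So the length is at least
$\frac12(M(y)-M(y(u)))-C\ell$ even in the larger disk $D_u$.
\end{proof}

\begin{lem}\label{l:strip}
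Let $[a,b]$ consist of regular heights, where $a<b\le\min(\bar y,y(s_*))$. Then
$\re Z$ oscillates by at most $C/q$ on every path in $D_{s_*}$ with heights in
$[a+2/q,\,b-1/q]$.
\end{lem}

\begin{proof}
Choose $s\le s_*$ with $y(s)=b$. In Lemma \ref{l:monom} we have $k\ge1$, and
$W=i/(kq\eta)$ is an approximate Fatou coordinate: $W\circ f_q=W+1+o(1)$. On
certain vertical lines, spaced by $2\pi/(kq)$, we have $\arg W=o(1)$. Start on
such a line at a height in $[a+1/q,b]$, and iterate $f_q$. While the orbit has
heights in $[a,b]$, the number $\re W$ grows by at least $1/2$ at each step.
Since $|W|$ is asymptotically proportional to $e^{kq\im Z}$, the orbit cannot
descend to height $a$, and it eventually rises above $b$. It is then in $D_s$.
Hence these vertical segments lie in $D_s$.

Take a point outside $D_s$ at height $b$. Follow its ray outwards until it
reaches height $a+1/q$. This path misses $D_s$, so it lies between two adjacent
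segments. Its images under $f_j$, $j<q$, are disjoint from $D_{s_*}$. They cut
the strip of heights $[a+2/q,b-1/q]$ into pieces of width at most $C/q$.
\end{proof}

\subsection{The barrier}
We now find a single barrier for all times up to $s_*$.

\begin{lem}\label{l:geod}
There is $o\in O$ such that $\re Z$ oscillates by at most $\ell^C/q$ on the
hyperbolic geodesic $\be$ of $D_{s_*}$ from $0$ to $o$.
\end{lem}

\begin{proof}
Set $y_*=y(s_*)$ and $M_*=M(y_*)$. Since $M_*\le\log\al+\ell^C$, the number
$qy_*$ exceeds every fixed power of $\ell$. By \eqref{e:green} and Lemma
\ref{l:eps}, we can choose $o$ so that $\be$ has length at most $-M_*+C\ell$.

The points of $O$ have heights at most $\eps_{s_1-1}\le q^{-98}$. Let $z$ be the
last point of $\be$ such that $P(z)$ has height $2/q$. It divides $\be$ into an
initial arc $\be_1$ and a final arc $\be_2$. By \eqref{e:rot}, all heights on
$\be_2$ are less than $1/q$. By \eqref{e:green},
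$\sum_{o'\in O}g_{s_1}(\cdot,o')\ge1/q$ on $\be_2$. So $\be_2$ lies within
$q^{-90}$ of $O$, and its diameter is $O(q^{-90})$.

The path $P(\be_2)\subset D_{s_*-1}$ joins height $2/q$ to $0$ and is not longer
than $\be_2$. Also, $y(s_*-1)=y_*+O(1/q)$. By Lemma \ref{l:climb}, the length of
$\be_2$ is at least $-M_*/2-\ell^C$. Hence the length of $\be_1$ is at most
$-M_*/2+\ell^C$. This leaves no room for detours. Namely, let
$1/q\le y<y'\le y_*+1/q$. Consider the subarc of $\be_1$ from its first visit to
height $y'$ to its last visit to height $y$. Applying Lemma \ref{l:climb} to
the two remaining subarcs, we see that its length is at most
\begin{equation}\label{e:detour}
\tfrac12(M(y)-M(y'))+\ell^C.
\end{equation}
The same holds for $y=0$ if we let the subarc end at $z$.

By Lemma \ref{l:eps}, $[0,y_*+1/q]$ splits into at most $C\ell^2$ intervals,
each of which either has the form $[a+2/q,b-1/q]$ of Lemma \ref{l:strip} or has
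length at most $\ell^C/q$. For an interval of the second kind,
\eqref{e:detour} is at most $\ell^C$. The function $g_{s_*}$ decreases along
$\be$, so the corresponding subarc stays below height $y_*+C/q$. Hence its
length in the coordinate $Z$ is at most $\ell^C/q$. Between consecutive subarcs
of this kind, $\be_1$ stays over an interval of the first kind, and Lemma
\ref{l:strip} applies. Finally, before $\be$ first reaches height $y_*+1/q$,
the function $\re Z$ is within $C\ell/q$ of the constant $\vt_{s_*}$, by
\eqref{e:coord}.
\end{proof}

\begin{prop}\label{p:long}
For $s_1\le s\le40q'$, we have $|\vt_s-\vt_{s_1}|\le\ell^C/q$ on $\C\sm\{0\}$.
\end{prop}

\begin{proof}
By Corollary \ref{c:short}, $|\vt_u-\vt_{s_1}|\lesssim1/q$ for
$u\in[s_1-25q,s_1]$. So Lemma \ref{l:geod} and Proposition \ref{p:barrier} give
$E(s_1,s_*)\le\ell^C/q$. By \eqref{e:coord}, all inclusions between the disks
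$D_s$, $s\ge s_1$, are $(C\ell/q)$-straight. Lemma \ref{l:convert} now proves
the claim for $s\le s_*$. It follows that $E(u,s_*)\le\ell^C/q$ for
$s_1\le u<s_*$.

Let $s_*\le s\le40q'$. Choose an integer $j$ with $u=s-j\in[s_*/2,s_*/2+1]$.
Above height $\bar y+C/q$, the map $P^j$ has the form $Z+j\om+O(1/q)$, because
$|\eta|\le7\al$ there and $j\le40q'$. By Lemma \ref{l:eps}, both $y(u)$ and
$y(s)$ are within $\ell^C/q$ of $\bar y$. By Lemma \ref{l:shape}, then,
$P^j:D_s\to D_u$ satisfies the assumptions of Lemma \ref{l:path} with
$Y=\ell^C/q$. It maps $D_s\sm D_{s+s_*/3}$ into $D_u\sm D_{s_*}$. Hence
\[
E(s,s+s_*/3)\lesssim E(u,s_*)+Y\le\ell^C/q.
\]
We cover $[s_*,40q']$ by $C\ell^5$ intervals of length $s_*/3$ and apply Lemma
\ref{l:convert} to each of them.
\end{proof}

\section{Landing rays and cutpoints}\label{s:land}

We can now prove Theorem \ref{t:angle} and the Main Theorem.

\subsection{The angle function}
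\begin{thm}\label{t:conv}
The functions $\vt_s$ converge uniformly on $\C\sm\{0\}$ to a function $\Theta$.
It has properties (1) and (2) of Theorem \ref{t:angle} with $A=\Theta(O)$. Set
$\kappa(s)=\sup|\Theta-\vt_s|$. Then $\kappa(40q)\lesssim q^{-1/9}$ for all
denominators $q$, and $\kappa(q^{100})\le(\log q)^C/q$ for long ones.
\end{thm}

\begin{proof}
By Lemma \ref{l:slow} and Corollary \ref{c:short}, we have
$|\vt_s-\vt_{40q}|\lesssim q^{-1/9}$ for $40q\le s\le40\exp(q^{1/20})$, since
$\frac16-\frac1{20}>\frac19$. Together with Proposition \ref{p:long}, this gives
the same bound for $40q\le s\le40q'$, whether $q$ is long or not. Denominators
grow at least geometrically. The convergence and the bounds on $\kappa$ follow.

Property (2) and the first half of (1) pass from $\vt_s$ to the limit. The map
$B_s=\vp_s^{-1}\circ P\circ\vp_{s+1}$ is a Blaschke product with
$\arg B_s'(0)=\om$. Since $\eps_s\to0$, its non-zero zeros tend to the points
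$e^{ix}$, $x\in A$. Hence $B_s(w)/w\to\la$ uniformly on $\overline\disk$ away
from these points. This gives the second half of (1).
\end{proof}

Only countably many values of $h$ are taken more than once. It remains to prove
the landing statement in (3).

Let us attach a piece of a level set of $\Theta$ to each $o\in O$. Take a
non-degenerate closed arc $I\subset\T$ disjoint from $A+\om$, with midpoint $x$.
For some $s_0$, we have $\Theta\in I$ on the domain
$V=\{|\vt_{s_0}-x|<|I|/4\}$, which stretches from $0$ to $\infty$. Let $U_o$ be
a component of $P^{-1}(V)$ that contains a Euclidean sector with vertex $o$. It
is unbounded. The connected set $\Theta(U_o)$ lies in the disjoint union
$A\cup(I-\om)$ and accumulates on $\Theta(o)$. Hence $\Theta=\Theta(o)$ on
$U_o$. Fix a closed arc $\sigma_o\subset U_o\cap\bd(D_1)$.

\subsection{Short loops}
First we choose a scale.

\begin{lem}\label{l:scale}
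There is a sequence of quadruples $(p,q,s,b)$, where $p<q$ are consecutive
denominators, such that $q\to\infty$, $s\ge q^2$, $\kappa(s)\le b$,
$b\log s\to0$, and either
\[
\text{\rm(A)}\ \ b=1/(10q),\qquad\text{or}\qquad
\text{\rm(B)}\ \ b=q^{-9/10}\ \text{ and }\ p\le q^{1/3}.
\]
\end{lem}

\begin{proof}
Suppose that only finitely many denominators are long. Given $q$, let $q_1$ be
the first denominator not less than $q^{10}$. Then $\log q_1\le\sqrt q$, and
$s=40q_1$ gives (A). Otherwise, let $q_1$ be long, let $s=q_1^{100}$, and let
$q$ be the first denominator not less than $q_1^{1/4}$. We get (A) if
$q\le q_1^{9/10}$, and (B) if not.
\end{proof}

\noindent\textbf{More notation.}
Fix a small $\nu>0$. Let $(p,q,s,b)$ be far out in the above sequence,
depending on $\nu$. The constants $C,c$ do not depend on $\nu$. Let $o$ be
given by Corollary \ref{c:visible}. For $0\le j<q$, let $J_j\subset\T$ be the
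closed arc with midpoint $\Theta(o)-j\om$ and length $6b$.

\begin{lem}\label{l:legs}
There are paths $\Ga_j$, $0\le j<q$, starting at $0$, such that
$P(\Ga_{j+1})=\Ga_j$, the path $\Ga_0$ ends on $\sigma_o$, and $\Theta\in J_j$
on $\Ga_j\sm\{0\}$. Each $\Ga_j$ consists of an \emph{inner} and an
\emph{outer} part. The inner part lies in $\{g_s\ge\nu/2\}$ and ends at a point
$z_j$ with $Z_s(z_j)=\Theta(o)-j\om+i\nu+o(1)$. The outer parts have total
Euclidean length at most $Cq\sqrt\nu$.
\end{lem}

\begin{proof}
Let $S=\{z\in D_0\sm\{0\}:|\Theta(z)-\Theta(o)|<3b\}$. This open set contains
$U_o\cap D_0$ and the sector $|\vt_s-\vt_s(o)|<b$ of $D_s$. Hence it contains
$\disk(o,s^{-C})$. Let $\sigma$ be the arc given by $g_s=\nu$ and
$|\vt_s-\vt_s(o)|\le b/2$. Go from $\sigma$ to $o$ along the axis of the sector,
and then to $\sigma_o$ within $U_o$. This path has quasihyperbolic length at
most $C(\nu/b+\log s)$ in $S$. Both $\sigma$ and $\sigma_o$ have diameter at
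least $s^{-C}$. Using a chain of Whitney squares, we see that the extremal
distance between them in $S$ is at most $C(\nu/b+\log s)$.

For $z\in D_0$, set
\[
\varrho_j(z)=\max\{|(P^j)'(z')|^{-1}:P^j(z')=z,\ \Theta(z')\in J_j\},\qquad
\varrho=\frac1q\sum_{j<q}\varrho_j,
\]
where an empty maximum is $0$. The integral of $\varrho_j^2$ is at most the area
of $D_0\cap\Theta^{-1}(J_j)$. A point of $\T$ lies in at most $Cqb$ of the arcs
$J_j$. Hence $\int\varrho^2\lesssim b$. By the definition of extremal length,
some path in $S$ from $\sigma$ to $\sigma_o$ has $\varrho$-length at most
$C(\nu+b\log s)^{1/2}\lesssim\sqrt\nu$. This is the outer part of $\Ga_0$. The
inner part is the geodesic of $D_s$ from $0$ to its starting point.

Let $\Ga_{j+1}$ be a lift of $\Ga_j$ starting at $0$. By induction and Theorem
\ref{t:angle}(1), the connected set $\Theta(\Ga_{j+1}\sm\{0\})$ lies in
$J_{j+1}\cup A$, and its closure meets $J_{j+1}$. So it lies in $J_{j+1}$.
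Therefore the length of the outer part of $\Ga_j$ is at most the
$\varrho_j$-length of the outer part of $\Ga_0$. The claims about inner parts
follow from Lemma \ref{l:schwarz}, since $\delta(s,s+q)\to0$.
\end{proof}

The path $\Ga_j$ ends on a ray $R_{t_j}$ at escape time $j+1$. Here
$dt_{j+1}=t_j$ and $h(t_j)\in J_j$. Let us connect these endpoints in pairs.

\begin{lem}\label{l:caps}
There is a set of at least $cq$ indices $j$ and an injective assignment
$j\mapsto j'$ with the following properties.
\begin{enumerate}
\item The arcs $J_j$ and $J_{j'}$ are joined by a complementary arc $I_j$ of
length between $c/q$ and $o(1)$, always on the same side of $J_j$.
\item The endpoints of $\Ga_j$ and $\Ga_{j'}$ are joined by a path, called a
\emph{cap}, made of segments of $R_{t_j}$ and $R_{t_{j'}}$ and of an
equipotential arc that crosses once every ray $R_t$ with $h(t)\in I_j$.
\item The total length of the caps is $o(q)$.
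\end{enumerate}
\end{lem}

\begin{proof}
A \emph{box} of level $n\ge0$ is the set of points with $n\le\tau\le n+1$ whose
external arguments lie in a given $d$-adic interval of length $d^{-n}$. Let
$r(t,n)$ be the length of $R_t\cap\{n\le\tau\le n+1\}$. By the Koebe theorem,
$r(t,n)^2$ is comparable to the area of the box containing this segment. The
total area of the boxes is finite. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:boxes}
\parbox{0.8\textwidth}{a sum of $O(q^2)$ terms $r(t,n)$ in which every box
occurs boundedly many times is $o(q)$.}
\end{equation}

The function $h$ equals $\Theta(o)$ within a fixed distance $c_1$ of $t_0$.
Pulling back as in Lemma \ref{l:legs}, we get $h(t)\in J_j$ if
$\|t-t_j\|\le c_1d^{-j}$. Suppose that $j,j'$ satisfy (1). Let $l_j$ be the
length of the arc between $t_j$ and $t_{j'}$ that contains $h^{-1}(I_j)$. Let
$n_j\ge0$ be the least integer with $c_1d^{-n_j}\le l_j$; then
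$n_j\le\min(j,j')$. Use the equipotential $\tau=n_j$ for the cap. By the Koebe
theorem, the length of the cap is at most $C$ times
\begin{equation}\label{e:cap}
\sum_{n=n_j}^{j}r(t_j,n)+\sum_{n=n_j}^{j'}r(t_{j'},n).
\end{equation}

\emph{Case \textup{(A)}.} The arcs $J_j$ are $2/q$-separated. Take all $j<q$,
and let $J_{j'}$ follow $J_j$ in the cyclic order. The arcs between $t_j$ and
$t_{j'}$ do not overlap, and $l_j\ge c_1d^{-n}$ for $n\ge n_j$. So every box
occurs boundedly many times in the sums \eqref{e:cap}, and \eqref{e:boxes}
applies.

\emph{Case \textup{(B)}.} Set $k=p\lceil q^{1/8}\rceil$ and $j'=j+k$. Then
$\|k\theta\|$ is comparable to $q^{-7/8}$, which is much larger than $b$. This
gives (1). Call $j$ \emph{bad} if the $q^{-6/7}$-neighborhood of
$\Theta(o)-j\om$ contains one of the $4d$ points $h(i/4d)$. If two indices are
bad because of the same point, then their difference is congruent to $np$
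modulo $q$ for some $n=O(q^{1/7})$. Since $pq^{1/7}=o(q)$, there is an interval
$L\subset[p,q-k)$ of at least $cq$ consecutive indices none of which is bad. We
use those $j$ for which $j,j+k\in L$.

For $j\in L$, the $h$-preimage of the above neighborhood is an arc of length at
most $1/(4d)$ that contains $t_j$, $t_{j+p}$ and $t_{j+k}$. Set
$\Delta_j=\|t_{j+p}-t_j\|$. Then $\Delta_{j-1}=d\Delta_j$ for $j\in L$, and
\[
0<l_j\le\Delta_j+\Delta_{j+p}+\dots+\Delta_{j+k-p}\le2\Delta_j.
\]
Discard the first $p$ indices of $L$. Now
$\|(d^p-1)t_j\|=\Delta_{j-p}=d^p\Delta_j$ for $j\in L$. Hence
\begin{equation}\label{e:sep}
\|t_i-t_j\|\ge\Delta_i-\Delta_j\ge\Delta_i/2\qquad(i<j;\ \ i,j\in L).
\end{equation}
Let $m_j$ be the least integer with $d^{-m_j}\le\Delta_j$. Then $m_{j+1}=m_j+1$
and $n_j\ge m_j-C$. By \eqref{e:sep}, a box of level $n$ meets boundedly many
rays $R_{t_j}$ with $j\in L$ and $n\ge m_j-C$. So \eqref{e:boxes} covers all
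terms of \eqref{e:cap} except the terms $r(t_{j+k},n)$ with
$m_j-C\le n<m_j+k$. Among these, every level occurs at most $Ck$ times. Their
sum is at most
\[
Ck\sum_{n\le q}\max_tr(t,n)\lesssim k\sqrt q\lesssim q^{23/24}.\qedhere
\]
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{t:angle}(3)]
In the Cremer case $\rho_s\to0$, and we set $\vp_\infty=0$. In the Siegel case,
let $\vp_\infty$ be the Riemann map of the Siegel disk with $\vp_\infty(0)=0$
and $\vp_\infty'(0)>0$. In both cases $\vp_s\to\vp_\infty$ locally uniformly.
Set $z_\nu(x)=\vp_\infty(e^{-\nu+ix})$.

For at least $cq$ of the indices $j$ of Lemma \ref{l:caps}, the cap and the
outer parts of $\Ga_j$ and $\Ga_{j'}$ have total length at most $C\sqrt\nu$.
Close up this path to a loop. In the Cremer case, use the two inner parts,
which have diameter $o(1)$. In the Siegel case, use the segment
$[z_j,z_{j'}]$, which has length $o(1)$ and lies in the Siegel disk. For every
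$x\in I_j$, the loop lies in $\disk(z_\nu(x),C\sqrt\nu)$.

Let $h(t)=x\in I_j$. The ray $R_t$ misses $\Ga_j$, $\Ga_{j'}$, $R_{t_j}$ and
$R_{t_{j'}}$, because $\Theta\ne x$ on them. It also misses $K$. So it crosses
the loop exactly once, transversally, on the equipotential arc. The loop
therefore has winding number $\pm1$ about the rest of the ray. Hence $R_t$
accumulates only within $C\sqrt\nu$ of $z_\nu(x)$.

Let $X_\nu$ be the union of these arcs $I_j$. The points $j\om$ are
$\pi/q$-separated, so $X_\nu$ has measure at least $c$. Thus the set of $x$
lying in infinitely many $X_{1/n}$ has positive measure. For almost every such
$x$, the limit $z(x)=\lim_{\nu\to0}z_\nu(x)$ exists, and the ray with $h(t)=x$
lands at $z(x)$. Off a countable set, $P$ maps this ray to the ray with
$h=x+\om$, and it maps $z(x)$ to $z(x+\om)$. By the ergodicity of the rotation,
the conclusion holds for almost every $x$.
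\end{proof}

\begin{proof}[Proof of the Main Theorem]
Passing to an iterate and translating, we may assume that the Cremer point is
fixed and equals $0$. By Theorem \ref{t:angle}, uncountably many rays land at
$0$.

Let $z,z'\ne0$ and $\Theta(z)\ne\Theta(z')$. Choose rays $R_t,R_{t'}$ landing at
$0$ such that $h(t),h(t')$ separate $\Theta(z)$ from $\Theta(z')$ in $\T$. For
large $s$, the level curves of $\vt_s$ through $z$ and $z'$ miss these rays.
They go to infinity along rays whose arguments are separated by $t,t'$. So
$R_t\cup\{0\}\cup R_{t'}$ separates $z$ from $z'$. In particular, $\Theta$ is
constant on every component of $K\sm\{0\}$.

Let $Q\ni0$ be a non-degenerate invariant continuum. Then $Q\subset K$, and $Q$
contains points $z\ne0$ arbitrarily close to $0$. For each fixed $j$, we have
$P^j(z)\in Q$ and $\Theta(P^j(z))-\arg z\to j\om$ as $z\to0$. Thus
$\Theta(Q\sm\{0\})$ is dense in $\T$, and $Q\sm\{0\}$ has infinitely many
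components. The last claim of the Main Theorem follows by combining the first
one with the landing theorem for repelling and parabolic points
\cite[\S18]{M}.
\end{proof}

\end{document}
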